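\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mb}{\overline{M}_g}
\newcommand{\Ms}{\overline{\mathcal{M}}_g}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cg}{\operatorname{cov.gen}}

\begin{document}

\title{The covering genus of $M_g$ is superlinear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a curve through a very general point of the moduli space of curves of large genus $g$ has geometric genus at least $c\,g^{5/3}$, where $c>0$ is an absolute constant. The best previous bound was linear in $g$. The same lower bound holds for the degree of the Hodge bundle of any non-isotrivial fibration having a very general curve among its fibres.
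\end{abstract}

\section*{Introduction}

\textbf{Notation:} The ground field is $\mathbb{C}$. We write $\Ms$ for the stack of stable curves of genus $g$, $\Mb\supset M_g$ for the coarse spaces, and $n=3g-3$. The Hodge class is $\lambda$, the boundary class is $\delta=\sum\delta_i$, and $\kappa=12\lambda-\delta$, which is ample \cite{CH}. The letters $A$ and $c$ stand for positive absolute constants, whose values may change from line to line. \emph{The genus $g$ is always assumed to exceed a suitable absolute constant.}

\medskip

The \emph{covering genus} $\cg(\Mb)$ is the least geometric genus of an irreducible curve through a very general point of $\Mb$. By the theorems of Harris, Mumford and Eisenbud \cite{HM,EH} it is at least $2$ for $g\ge 24$. The problem of estimating its growth was raised by Farkas (\cite{F1}, Question 4.4), who conjectured a logarithmic lower bound, and again in \cite{BDELU}, Problem 4.4. Very recently Farkas \cite{F2} has proved a linear bound. Combining his method with the work of Bakker and Grushevsky \cite{BG} on the slope of $\Mb$, he obtains
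\[
\liminf_{g\to\infty}\ \cg(\Mb)/g\ \ge 1 .
\]
His bound comes from a count of parameters: by Arakelov's rigidity theorem the curves of a covering family, marked at their points of bad reduction, must depend on at least $3g-4$ moduli. This leaves open whether the growth is in fact linear. We show that it is not.

\begin{theorem}\label{T:1}
There is an absolute constant $c>0$ such that, for all large $g$,
\[
\cg(\Mb)\ \ge\ c\,g^{5/3}.
\]
\end{theorem}

In terms of fibred surfaces we have the following more complete statement. No assumption is made on the singular fibres.

\begin{theorem}\label{T:2}
Let $f:X\to B$ be a non-isotrivial fibration of a projective nonsingular surface over a curve of genus $b$. Assume that one of its fibres is a very general curve of large genus $g$. Then
\[
b\ge c\,g^{5/3},\qquad \deg f_*\omega_{X/B}\ge c\,g^{5/3},\qquad \chi(\cO_X)\ge c\,g^{8/3}.
\]
\end{theorem}

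The proof rests on the conormal bundle $\cK$ of a member $B$ of a covering family. This is a subsheaf of a trivial bundle, and therefore it is the direct sum of a trivial bundle $\cO_B^{\,q}$ and of a bundle all of whose slopes are $\le -1$ (Lemma \ref{L:split}). Expanding modular forms along $B$ we find
\begin{equation}\label{E:i1}
\kappa^n\ \le\ 48^n\,g^{Aq}\,(\lambda\cdot B)^{\,n-q}
\end{equation}
(Theorem \ref{T:main}). Now $\kappa^n/n!$ is essentially the Weil--Petersson volume of $M_g$, so that $(\kappa^n)^{1/n}$ has order $g^{5/3}$. Thus (\ref{E:i1}) is what we need, provided $q$ is small. On a product of curves there are covering families with $q=n-1$, so here a special property of $M_g$ must intervene. It is the following: sections of $\cK$ are relative bicanonical forms on the surface $X$. They map $X$ onto a surface of low degree in $\PP^{q-1}$, and Castelnuovo's bound gives
\begin{equation}\label{E:i2}
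q\le A\sqrt{b}
\end{equation}
when $B$ maps birationally onto its image in $\Mb$ (Theorem \ref{T:q} and Proposition \ref{P:chi}).

I do not know whether the exponent $5/3$ is optimal, nor do I know any polynomial upper bound for $\cg(\Mb)$.

In \S\ref{S:fib} we estimate the contributions of the fibres which are not semistable. Covering fibrations and their conormal bundles are studied in \S\ref{S:cov}, and the integer $q$ is bounded in \S\ref{S:q}. In \S\ref{S:mult} we give a rough bound for the multiplicities of modular forms, which accounts for the factor $g^{Aq}$. Inequality (\ref{E:i1}) is the object of \S\ref{S:main}, and the two theorems are deduced in \S\ref{S:end}.

\section{Fibrations}\label{S:fib}

A \emph{fibration} $f:X\to B$ is a surjective morphism with connected fibres of genus $g$ from a projective nonsingular surface to a projective nonsingular curve, whose genus is denoted by $b$. The numbers in Theorem \ref{T:2} do not change under blow-ups, so we always take $f$ relatively minimal. We put
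\[
K_f=K_X-f^*K_B,\qquad \chi_f=\deg f_*\omega_{X/B}=\chi(\cO_X)-(g-1)(b-1).
\]
It is classical (see \cite{B}) that $K_f$ is nef, and Noether's formula gives
\begin{equation}\label{E:noether}
K_f^2\le 12\chi_f .
\end{equation}
Let $\varphi:B\to\Mb$ be the moduli map, and let $\lambda_f,\delta_f\in\mathbb{Q}$ be the degrees of $\varphi^*\lambda$ and $\varphi^*\delta$. Since $\kappa$ is ample,
\begin{equation}\label{E:delta}
0\le\delta_f\le 12\lambda_f .
\end{equation}

Let $S\subset B$ be the set of points with singular fibre. Take $p\in B$ and a local coordinate $z$ at $p$. After a base change $z=t^e$ the family has a stable model $Z\to D$ over the $t$-disc, with central fibre $C_p$. The rotation $t\mapsto\zeta t$, where $\zeta=\exp(2\pi i/e)$, lifts to $Z$ and induces an automorphism $\sigma_p$ of $C_p$. We have $p\notin S$ if and only if $C_p$ is smooth and $\sigma_p=1$. A node of $C_p$ at which $Z$ has equation $xy=t^k$ is said to have \emph{thickness} $k/e$. If $\delta(p)$ is the sum of the thicknesses, then $\delta_f=\sum_p\delta(p)$.

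The \emph{age} of a linear map of finite order with eigenvalues $\exp(2\pi i w_j)$, $0\le w_j<1$, is $\sum w_j$. For $m=1,2$ let $a_m(p)$ be the age of $\sigma_p^*$ on $H^0(C_p,\omega_{C_p}^m)$.

\begin{definition}
For $m=1,2$ we denote by $\cE_m$ the following extension to $B$ of the bundle $f_*\omega_{X/B}^m$ on $B\setminus S$. Its sections near $p\in S$ are those $\eta$ such that $t^{e-1}\eta$ is a regular section of $\omega_{Z/D}^m$.
\end{definition}

Choose a basis $(\eta_j)$ of the direct image of $\omega^m_{Z/D}$ consisting of eigenvectors, with eigenvalues $\zeta^{k_j}$, $0\le k_j<e$. Then $(t^{-k_j}\eta_j)$ is a local basis of $\cE_m$. In particular \emph{the pullback of $\cE_m$ to $D$ contains the direct image of $\omega_{Z/D}^m$}. Using Mumford's formula for $m=2$ we also get
\begin{equation}\label{E:deg}
\deg\cE_1=\lambda_f+\sum_p a_1(p),\qquad
\deg\cE_2=13\lambda_f-\delta_f+\sum_p a_2(p).
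\end{equation}

\begin{lemma}\label{L:E}
We have $\cE_1=f_*\omega_{X/B}$ and $\cE_2\subset f_*\omega_{X/B}^2$. In particular $\chi_f\ge\lambda_f$.
\end{lemma}

\begin{proof}
A meromorphic $2$-form $\eta\wedge dz$ is holomorphic near $f^{-1}(p)$ if and only if its pullback $e\,t^{e-1}\eta\wedge dt$ is holomorphic on a resolution of $Z$. Since $Z$ has only rational double points, this proves the first assertion.

At a general point of a component of $f^{-1}(p)$ of multiplicity $\nu$ choose coordinates $(u,v)$ with $z=u^\nu$. There $\omega_{X/B}$ is generated by $u^{1-\nu}dv$. Write a section of $\cE_2$ as $\eta=h(u,v)\,dv^2$. The pair $(Z,C_p)$ is log canonical. Hence the form $t^{e-1}h\,(dv\wedge dt/t)^2$ has at most a double pole along any divisor lying over $t=0$. Along a divisor lying over our component, $dv\wedge dt/t$ has exactly a simple pole, so $t^{e-1}h$ is regular there. Thus $\operatorname{ord}_u h>-\nu$, and $\operatorname{ord}_u h\ge 1-\nu\ge 2(1-\nu)$, as required.
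\end{proof}

The next lemma is a variant of the age estimates of Farkas. The count of eigenspaces and the use of the thickness of nodes follow \cite{F2}, \S3.

\begin{lemma}\label{L:age}
For every $p\in S$ we have:
\begin{description}
\item[(i)] $a_1(p)\le A\,(a_2(p)+\delta(p))$;
\item[(ii)] $1\le \frac12a_2(p)+A\,\delta(p)$.
\end{description}
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_p$ and $a_m=a_m(p)$. Let $\Gamma_v$ be the components of the normalization of $C_p$. Let $h_v$ be the genus of $\Gamma_v$, and $D_v$ the divisor of its $n_v$ points lying over nodes. There is an equivariant exact sequence
\[
0\to\bigoplus_v H^0(2K_{\Gamma_v}+D_v)\to H^0(\omega_{C_p}^2)\to\mathbb{C}^{\{\mathrm{nodes}\}}\to0 ,
\]
and the $v$-th summand has dimension $d_v=3h_v-3+n_v$. By Hurwitz's bound, an automorphism of $(\Gamma_v,D_v)$ has order at most $42(2h_v-2+n_v)\le 42(d_v+1)$. Call $v$ \emph{moved} if $\sigma$ does not restrict to the identity of $\Gamma_v$, and \emph{large} if $d_v\ge8$. We begin with three observations.

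(a) A map which permutes cyclically $l\ge2$ summands of dimension $d$ has age at least $d(l-1)/2\ge dl/4$. Hence at most $4a_2$ nodes are not fixed by $\sigma$.

(b) The sum of the $d_v$ over all large moved $v$ is at most $10^4a_2$. By (a) it suffices to consider a large component on which $\sigma$ induces an automorphism of order $m\ge2$. Put $d=d_v$, so that $m\le48d$. An eigenspace of dimension $r$ in $H^0(2K_{\Gamma_v}+D_v)$ contains a non-zero section vanishing on $r-1$ general orbits. Therefore
\[
m(r-1)\le4h_v-4+n_v\le 4d/3 .
\]
So the eigenvalues $\exp(2\pi iw)$ with $0\le w<10^{-3}$ have total multiplicity at most
\[
\Big(1+\frac{m}{1000}\Big)\Big(1+\frac{4d}{3m}\Big)\le 1+0.72\,d\le 0.9\,d .
\]
The remaining ones contribute at least $10^{-4}d$ to $a_2$.

(c) If $\sigma^M$ is the identity on both branches of a node, then the node has thickness at least $1/M$. Indeed, the smoothing parameter $t^k$ transforms like the product of the cotangent lines of the two branches, so $\zeta^{Mk}=1$.

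We prove (i). The age $a_1$ is at most the codimension of the invariant subspace of $H^0(\omega_{C_p})$. This is at most the sum of $h_v+n_v\le d_v+3$ over the moved $v$. By (b) the large ones contribute at most $Aa_2$. Each of the others contributes at most $10$, so we only have to count them. Each contains a node, because $3g-3\ge8$, and a node lies on at most two components. By (a) and (b), at most $Aa_2$ nodes are either not fixed by $\sigma$ or lie on a large moved component. At any other node $\sigma^2$ preserves both branches and has bounded order on them. By (c) there are at most $A\delta(p)$ such nodes.

To prove (ii) we may assume $a_2<2$. Then every moved component has $d_v<2\cdot10^4$. Since $g$ is large and $p\in S$, the curve $C_p$ cannot be smooth. Take any node. Its orbit has length less than $8$, by (a), and the components through it either are not moved or have bounded $d_v$. Hence (c) applies with $M$ bounded by an absolute constant.
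\end{proof}

\section{Covering fibrations}\label{S:cov}

Let $M_g^\circ\subset M_g$ be the open set of curves without automorphisms. It carries a universal family. Hence a morphism $B\to\Mb$ whose image meets $M_g^\circ$ is the moduli map of a unique fibration.

\begin{definition}
A \emph{covering family} is a smooth projective family $\cU\to T$ of connected curves over a nonsingular irreducible variety of dimension $n-1$, together with a dominant morphism $\Phi:\cU\to\Mb$. A \emph{covering fibration} is the fibration $f:X\to B$ defined by a very general member $B$ of a covering family. We denote by $b_0$ the geometric genus of $\Phi(B)$.
\end{definition}

We will shrink $T$ freely. Replacing the members by the normalizations of their images gives a covering family of curves of genus $b_0\le b$, which map birationally onto their images.

A covering fibration is non-isotrivial, and its very general fibre is a very general curve. Such a curve has simple Jacobian, hence no morphism of degree $\ge2$ onto a curve of positive genus, and its gonality is at least $(g+2)/2$ (see \cite{ACGH}).

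\begin{lemma}\label{L:red}
There is a countable union $\Sigma$ of proper closed subsets of $M_g$ with the following property. If a non-isotrivial fibration has a smooth fibre whose class is not in $\Sigma$, then there is a covering fibration with the same $b$ and the same $\chi_f$.
\end{lemma}

\begin{proof}
The non-constant morphisms from projective nonsingular curves to $\Mb$ whose image meets $M_g^\circ$ form countably many algebraic families. By spreading out relatively minimal models and by noetherian induction, we may assume that each family has a nonsingular irreducible base on which $\chi_f$ is constant. Let $\Sigma$ be the union of $M_g\setminus M_g^\circ$ and of the closures in $M_g$ of the loci swept out by the non-dominant families. A dominant family stays dominant when its base is cut down to dimension $n-1$ by general hyperplanes.
\end{proof}

\begin{lemma}\label{L:HM}
A covering fibration satisfies $0<\lambda_f\le4(b-1)$.
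\end{lemma}

\begin{proof}
The first inequality holds because $\kappa$ is ample. By Theorems 1 and 2 of \cite{HM}, we have $K_{\Mb}=13\lambda-2\delta-\delta_1$, and pluricanonical forms on the regular locus of $\Mb$ extend to a resolution $\widetilde M$. For large $g$ there is an effective $\mathbb{Q}$-divisor of class $a\lambda-2\delta_0-\sum_{i\ge1}b_i\delta_i$ with $a\le25/2$ and all $b_i\ge3$. One takes a multiple of the Brill--Noether divisor if $g$ is odd, and of the Petri divisor if $g$ is even (\cite{EH}, Theorems 1 and 2). So $K_{\Mb}-\frac12\lambda$ is $\mathbb{Q}$-effective. Since a multiple of $\lambda$ is base point free, the extension theorem shows that $K_{\widetilde M}-\frac12\lambda$ is $\mathbb{Q}$-effective too. As $\Phi$ is generically finite, the same holds for $K_{\cU}-\frac12\Phi^*\lambda$. Now restrict to $B$.
\end{proof}

The cotangent bundle of $\Ms$ with logarithmic poles along the boundary is the direct image of the square of the relative dualizing sheaf. So the dual of the Kodaira--Spencer map is a non-zero rational map from $\cE_2$ to $\omega_B$. Its kernel is a subbundle
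\[
\cK\subset\cE_2
\]
of rank $n-1$, which we call the \emph{conormal bundle} of $f$.

The next proposition expresses the fact that $f$ moves in all directions. For fibrations over $\PP^1$ with arbitrary singular fibres, the corresponding global generation statement and the numerical inequality it implies are due to Sernesi \cite{S}. A version for any $b$, in terms of ages, is Proposition 2.8 of \cite{F2}. We need a logarithmic form.

\begin{prop}\label{P:def}
If $f$ is a covering fibration, then $\cK$ is isomorphic to a subsheaf of $\cO_B^{\,n-1}$, and
\[
\deg\cE_2\le2b-2+\#S .
\]
\end{prop}

\begin{proof}
After shrinking $T$ there is a divisor $\cS\subset\cU$, \'etale over $T$ and cutting $S$ on $B$, such that $\Phi$ comes from a smooth family of curves over $\cU\setminus\cS$. We may also assume the following. In local coordinates $(z,y_1,\dots,y_{n-1})$, where $\cS=\{z=0\}$ and the $y_i$ come from $T$, this family has a stable model after a base change $z=t^e$.

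Pulling back logarithmic forms from $\Ms$, we associate with each relative quadratic differential on this model a combination of $dz/z,dy_1,\dots,dy_{n-1}$ with holomorphic coefficients. Restrict this to $B$. For a section of $\cE_2$ the coefficients are invariant under $t\mapsto\zeta t$ and have poles of order less than $e$. So they are holomorphic functions of $z$. We obtain a homomorphism
\[
\cE_2\longrightarrow\Omega^1_{\cU}(\log\cS)|_B
\]
of bundles of rank $n$, which is injective because $\Phi$ is generically \'etale and $B$ is general. Both assertions now follow from the exact sequence
\[
0\to\cO_B^{\,n-1}\to\Omega^1_{\cU}(\log\cS)|_B\to\omega_B(S)\to0 .\qedhere
\]
\end{proof}

\begin{prop}\label{P:chi}
A covering fibration satisfies $\chi_f\le A(b-1)$.
\end{prop}

\begin{proof}
By (\ref{E:delta}), (\ref{E:deg}), Proposition \ref{P:def} and Lemma \ref{L:age}(ii),
\[
\sum_pa_2(p)\le2b-2+\#S\le2b-2+\frac12\sum_pa_2(p)+A\delta_f .
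\]
Lemma \ref{L:HM} and (\ref{E:delta}) give $\delta_f\le48(b-1)$, so $\sum a_2(p)\le A(b-1)$. Since $\chi_f=\lambda_f+\sum a_1(p)$, we conclude by Lemmas \ref{L:age}(i) and \ref{L:HM}.
\end{proof}

From now on we write
\[
q=h^0(B,\cK).
\]

\begin{lemma}\label{L:split}
If $f$ is a covering fibration, then $\cK\cong\cO_B^{\,q}\oplus\cK'$, where every non-zero subsheaf of $\cK'$ has slope $\le-1$.
\end{lemma}

\begin{proof}
Embed $\cK$ in $\cO_B^{\,n-1}$. Then $H^0(\cK)$ is a subspace of $\mathbb{C}^{n-1}$. Let $V$ be a complement and put $\cK'=\cK\cap(V\otimes\cO_B)$. This gives the decomposition, with $H^0(\cK')=0$. If $\mathcal{G}\subset\cK'$ has rank $\rho$, a general projection embeds $\mathcal{G}$ in $\cO_B^{\,\rho}$, with cokernel of length $-\deg\mathcal{G}$. Therefore $0=h^0(\mathcal{G})\ge\rho+\deg\mathcal{G}$.
\end{proof}

\section{Sections of the conormal bundle}\label{S:q}

\begin{theorem}\label{T:q}
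Let $f$ be a covering fibration with $q\ge9$. Then
\[
(q-3)^2\,(b_0-1)\le 8\,(K_f^2)^2 .
\]
\end{theorem}

\begin{proof}
By Lemma \ref{L:E}, $H^0(\cK)$ is a subspace of $H^0(X,2K_f)$. It defines a rational map
\[
\psi:X\dashrightarrow\PP^{q-1}.
\]
By Lemma \ref{L:split} this subspace restricts injectively to a general fibre $F_t$, $t\in B$. So the curve $\psi(F_t)$ is non-degenerate, and has degree at least $q-1$.

The restriction of $\psi$ to a very general fibre is birational onto its image. Otherwise the image would be rational, and we would get
\[
4g-4\ge(q-1)\,\frac{g+2}{2}\ge4g+8 .
\]
Since $f$ is non-isotrivial, it follows that the image $Y$ of $\psi$ is a surface. Let $d=\deg Y$ and $m=\deg\psi$. Since $Y$ is non-degenerate and $K_f$ is nef,
\begin{equation}\label{E:md}
d\ge q-2,\qquad md\le4K_f^2 .
\end{equation}
We distinguish two cases.

\emph{Case 1: a general point of $Y$ lies on only one of the curves $\psi(F_t)$.} Then these curves are the fibres of a rational map from $Y$ to a nonsingular curve $B_1$. The curve $\psi(F_t)$ determines $F_t$ up to isomorphism, so $B_1$ dominates $\Phi(B)$ and has genus at least $b_0$. A general hyperplane section of $Y$ is an irreducible non-degenerate curve of degree $d$ in $\PP^{q-2}$, and it covers $B_1$ with degree at least $q-1$. Let $\gamma$ be its geometric genus. Hurwitz's formula and Castelnuovo's bound (\cite{ACGH}, Ch.~III) give
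\[
(q-1)(b_0-1)\le\gamma-1\le\frac{d^2}{2(q-3)} ,
\]
and we conclude by (\ref{E:md}).

\emph{Case 2: a general point of $Y$ lies on at least two of the curves $\psi(F_t)$.} Let $\widetilde Y$ be a resolution of $Y$. We claim that $\widetilde Y$ is regular. For very general $t$ the Jacobian of $F_t$ is simple and, $f$ being non-isotrivial, it is not isogenous to a factor of $\operatorname{Alb}(\widetilde Y)$. So the Albanese map contracts the curves $\psi(F_t)$. If it were non-constant, these would be components of its fibres, and we would be in Case 1. This proves the claim.

Let $W\subset B\times\widetilde Y$ be the closure of the image of $(f,\psi)$. It is a divisor birational to $X$, hence of degree $m$ over $\widetilde Y$. Since $\widetilde Y$ is regular, $\cO(W)\cong L_1\boxtimes L_2$ for line bundles $L_1$ on $B$ and $L_2$ on $\widetilde Y$, and $\deg L_1=m$. So $t\mapsto\psi(F_t)$ is a non-constant map from $B$ to the projective space $|L_2|$, and its image has degree at most $m$. As before, this image dominates $\Phi(B)$. Therefore, by (\ref{E:md}),
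\[
b_0\le\frac{(m-1)(m-2)}{2}\le\frac{8\,(K_f^2)^2}{(q-2)^2}.\qedhere
\]
\end{proof}

\section{Multiplicities of modular forms}\label{S:mult}

A \emph{modular form of weight $k$} is a section of $\lambda^k$ on $\Ms$. The \emph{systole} of a smooth curve is the length of its shortest closed hyperbolic geodesic. We will use the following theorem of Rafi and Tao \cite{RT}: for small $\varepsilon>0$, the set of curves with systole $\ge\varepsilon$ has diameter at most $A\log(g/\varepsilon)$ in the Teichm\"uller metric of $M_g$.

The proof below works at a point where the norm of the form is largest. This device is classical for Siegel modular forms; see \cite{E}.

\begin{prop}\label{P:mult}
A non-zero modular form of weight $k>0$ has multiplicity at most $k\,g^A$ at every curve $C$ whose systole is greater than $1/g$.
\end{prop}

\begin{proof}
Let $s$ be the form. Choose a non-zero section $s_0$ of some power $\kappa^{k_0}$ and replace $s$ by $s^{k_0}s_0^k$. This divides the ratio of multiplicity to weight by at most $13$. So we may assume that $s$ has weight $k$ and vanishes to order at least $k/13$ along every boundary divisor. The Hodge metric has at most logarithmic growth at the boundary. Hence the norm $\|s\|$ attains its maximum at a smooth curve $C_0$.

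For $C'$ in Teichm\"uller space let $K(C')$ be the least dilatation of a quasiconformal map $C_0\to C'$ compatible with the markings. The space $H^{1,0}(C')$ is the graph of a linear map $P:H^{1,0}(C_0)\to H^{0,1}(C_0)$, which depends holomorphically on $C'$. Write the singular values of $P$ as $\tanh\rho_1,\dots,\tanh\rho_g$. If $(\omega_j)$ is an orthonormal basis of $H^{1,0}(C_0)$, then
\[
\tau=\bigwedge_j(\omega_j+P\omega_j)
\]
is a holomorphic frame of $\lambda$, of norm $\prod_j(\cosh\rho_j)^{-1}$. The numbers $\exp(\pm2\rho_j)$ are the eigenvalues of the squared Hodge norm of $C'$ with respect to that of $C_0$ on $H^1(C_0,\mathbb{R})$. A $K$-quasiconformal map changes Dirichlet integrals by a factor at most $K$, so $\exp(2\rho_j)\le K(C')$. Writing $s=F\tau^k$ we obtain
\begin{equation}\label{E:F}
|F(C')|\ \le\ \|s(C')\|\,K(C')^{kg/2}\ \le\ |F(C_0)|\,K(C')^{kg/2}.
\end{equation}

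We first show that $C_0$ has systole at least $c/g$. Suppose that $C_0$ contains a homotopically non-trivial flat cylinder of circumference $2\pi$ and length $2m$. For $\operatorname{Re}w<2m$ replace it by a cylinder of length $l=2m-\operatorname{Re}w$, glued with a twist $\theta=\operatorname{Im}w$. The resulting curves $C_w$ form the plumbing family $xy=e^w$, which extends to a stable curve at $e^w=0$. The affine map between the two cylinders gives
\[
K(C_w)\le\frac{2m}{l}+\frac{l}{2m}+\frac{\theta^2}{2ml}.
\]
Put $h(w)=F(C_w)\,e^{-kw/13}$. By the first inequality in (\ref{E:F}) and the vanishing of $s$ along the boundary, $h$ has at most polynomial growth on the half-plane $\operatorname{Re}w\le m$. So $\log|h(0)|$ is at most the Poisson integral of $\log|h|$ over the line $\operatorname{Re}w=m$. On this line $K(C_w)\le\frac52(1+\theta^2/m^2)$. Therefore (\ref{E:F}) gives
\[
\frac{km}{13}\le\frac{kg}{2}\int_{-\infty}^{\infty}\log\Big(\frac52(1+x^2)\Big)\frac{dx}{\pi(1+x^2)}=\frac{kg}{2}\log10 .
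\]
Thus $m\le15g$. The collar about a short geodesic of length $\ell$ has modulus at least $c/\ell$, so the claim follows.

By the theorem of Rafi and Tao we can now mark $C$ so that $K(C)\le g^A$. We may assume $C\ne C_0$. Consider the Teichm\"uller disc $z\mapsto C(z)$, $|z|<1$, with $C(0)=C_0$ and $C(r)=C$ for some $0<r<1$. We have $K(C(z))=(1+|z|)/(1-|z|)$, so $1-r\ge g^{-A}$. Let $\mu$ be the multiplicity of $s$ at $C$. Jensen's formula on the circle of radius $R=(1+r)/2$, together with (\ref{E:F}), gives
\[
\mu\,\frac{1-r}{2}\le\mu\log\frac Rr\le\frac{kg}{2}\log\frac{4}{1-r}.
\]
This proves the proposition.
\end{proof}

\section{The main estimate}\label{S:main}

We count modular forms according to their order of vanishing along $B$. Counts of this kind were used by Hartshorne \cite{H} for subvarieties with ample normal bundle, and are close to the proofs of boundedness for Fano manifolds, such as \cite{N}.

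\begin{theorem}\label{T:main}
A covering fibration satisfies
\[
\kappa^n\le48^n\,g^{Aq}\,\lambda_f^{\,n-q}.
\]
\end{theorem}

\begin{proof}
The numbers $q$ and $\lambda_f$ are the same for all general members of the covering family. The curves with systole greater than $1/g$ form a non-empty analytic open set, so we may choose $B$ meeting it. By Proposition \ref{P:mult} there is an integer $N\le g^A$ such that every non-zero form of weight $k$ has multiplicity at most $kN$ at a general point of $\Phi(B)$.

Let $k$ be sufficiently divisible. Then $\lambda^k$ descends to $\Mb$, and its pullback to $B$ is a line bundle $L$ of degree $k\lambda_f$. Let $V_j\subset H^0(\Ms,\lambda^k)$ be the space of forms with multiplicity at least $j$ along $\Phi(B)$. Thus $V_j=0$ for $j>kN$.

The term of order $j$ in the Taylor expansion of $s\in V_j$ is a rational section of $\Sym^j\cK\otimes L$, which vanishes only if $s\in V_{j+1}$. We claim that it is regular. Let $p\in B$, and let $D\to\Ms$ be the map given by the stable model at $p$. The $(j-1)$-jet of $s$ vanishes identically along $D$. So its $j$-jet is a regular section of the pullback of $\Sym^j\Omega^1_{\Ms}\otimes\lambda^k$. But the pullback of $\Omega^1_{\Ms}$ is contained in the direct image of $\omega_{Z/D}^2$, and hence in the pullback of $\cE_2$. Since $\cK$ is a subbundle of $\cE_2$, the claim follows.

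By Lemma \ref{L:split} we therefore have inclusions
\[
V_j/V_{j+1}\ \subset\ \bigoplus_{i=0}^{j}\Sym^{j-i}\mathbb{C}^q\otimes H^0(B,\Sym^i\cK'\otimes L).
\]
In characteristic zero the maximal slope is additive in tensor products. So all subsheaves of $\Sym^i\cK'\otimes L$ have slope at most $k\lambda_f-i$. This bundle thus has no sections if $i>k\lambda_f$. For any $i$, it has no non-zero section vanishing at $k\lambda_f+1$ given points, so its $h^0$ is at most $k\lambda_f+1$ times its rank. Let $r=n-1-q$ be the rank of $\cK'$. Adding up we find
\[
h^0(\Ms,\lambda^k)\le\binom{kN+q}{q}\binom{k\lambda_f+r}{r}(k\lambda_f+1).
\]
On the other hand $h^0(\lambda^k)\ge h^0(\kappa^{k/12})$, and $\kappa$ is ample. Dividing by $k^n$ and letting $k\to\infty$ we obtain
\[
\frac{\kappa^n}{12^n\,n!}\le\frac{N^q\,\lambda_f^{\,r+1}}{q!\,r!}.
\]
Finally $n!/(q!\,r!)=n\binom{n-1}{q}\le4^n$.
\end{proof}

\section{The covering genus}\label{S:end}

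Schumacher and Trapani \cite{ST} proved that $\kappa^n/n!\ge c^g(2g)!$. By Stirling's formula this gives
\[
(\kappa^n)^{1/n}\ge c\,g^{5/3}.
\]
If $q\le g/\log g$, then $g^{Aq/n}$ is bounded. So Theorem \ref{T:main} implies that, for a covering fibration,
\begin{equation}\label{E:final}
q\le\frac{g}{\log g}\quad\Longrightarrow\quad\lambda_f\ge c\,g^{5/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:1}]
By Lemma \ref{L:red} it suffices to show that $b_0\ge c\,g^{5/3}$ for every covering fibration. Passing to the normalizations of the images, we may assume $b=b_0$. We may also assume $b\le g^{5/3}$. If $q\ge9$, then Theorem \ref{T:q}, (\ref{E:noether}) and Proposition \ref{P:chi} give
\[
(q-3)^2(b-1)\le 8\,(12\chi_f)^2\le A\,(b-1)^2 .
\]
Since $b\ge2$ by Lemma \ref{L:HM}, inequality (\ref{E:i2}) holds in all cases. Thus $q\le Ag^{5/6}\le g/\log g$. By Lemma \ref{L:HM} and (\ref{E:final}) we conclude that
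\[
4(b-1)\ge\lambda_f\ge c\,g^{5/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
By Lemma \ref{L:red} we may assume that $f$ is a covering fibration. We have just seen that $b\ge b_0\ge c\,g^{5/3}$. Hence
\[
\chi(\cO_X)=\chi_f+(g-1)(b-1)\ge c\,g^{8/3}.
\]
To bound $\chi_f$ we may assume $\chi_f\le g^{5/3}$. Theorem \ref{T:q} and (\ref{E:noether}) then give
\[
q\le9+\frac{A\chi_f}{\sqrt{b_0-1}}\le Ag^{5/6}.
\]
So $\chi_f\ge\lambda_f\ge c\,g^{5/3}$, by Lemma \ref{L:E} and (\ref{E:final}).
\end{proof}

\begin{remark}
Some generality assumption on the fibre is necessary. Every hyperelliptic curve of genus $g$ belongs to a non-isotrivial pencil of curves of bidegree $(2,g+1)$ on $\PP^1\times\PP^1$, and such a pencil gives a fibration with $b=0$ and $\chi_f=g$.
\end{remark}

\end{document}
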